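\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PGL}{\operatorname{PGL}_2}
\newcommand{\sll}{\mathfrak{sl}_2}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bs}{\backslash}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\bG}{\mathbf{G}}
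\newcommand{\bH}{\mathbf{H}}

\begin{document}

\title{Closed $\PGL(\qp)$-orbits and arithmeticity of $p$-adic Schottky groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\K$ be the unramified quadratic extension of $\qp$, where $p>2$, and put $G=\PGL(\K)$ and $H=\PGL(\qp)$.
We prove that a lattice $\Gamma<G$ is arithmetic as soon as $\Gamma\bs G$ contains infinitely many closed $H$-orbits.
This settles, for these groups, the non-Archimedean form of the question of Reid and McMullen on totally geodesic surfaces.

The theorem extends to infinite covolume.
For a highly-branched Schottky group $\Gamma$, infinitely many closed $H$-orbits meet the convex core if and only if one does and $\Gamma$ is contained in an arithmetic lattice.
\end{abstract}
\maketitle

\section{Introduction}

By the theorems of Ratner \cite{R1} and Shah \cite{Sha}, a geodesic plane in a hyperbolic $3$-manifold of finite volume is closed or dense.
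These theorems do not say how many planes are closed.
An arithmetic manifold with one closed plane has infinitely many, and Reid and McMullen asked whether infinitely many closed planes force arithmeticity.
Margulis and Mohammadi \cite{MM} proved this for closed $3$-manifolds.
Bader, Fisher, Miller and Stover \cite{BFMS} proved it, with maximal totally geodesic submanifolds in place of planes, for real hyperbolic manifolds of finite volume in all dimensions.

In infinite volume, the closed or dense dichotomy holds in the convex core of an acylindrical manifold \cite{MMO,MMO2,BO}.
Lee and Oh \cite{LO} have studied finiteness of submanifolds contained in the core, and Miller \cite{Mil} has recently studied arithmeticity for real hyperbolic manifolds with Fuchsian ends.
Jeoung and Lim \cite{JL} carried the dichotomy over to a $p$-adic field.
Their key idea is that a lower bound on the degrees in the convex hull of the limit set makes its intersection with an $H$-subtree branch at bounded intervals.
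This provides the thick recurrence on which the unipotent blowup of \cite{MMO} runs.

In this article we use that idea to count closed orbits.
The question is natural in the $p$-adic setting because lattices there move in continuous families \cite{Lub}.
Thus almost all lattices are non-arithmetic, and their traces need not be algebraic.
To our knowledge, no analog of \cite{MM,BFMS} was known over a non-Archimedean field, even for lattices.

Fix an odd prime $p$, let $\K=\qp(\omega)$ with $\omega^2\in\zp^\times$ a non-square, and let
$$G=\PGL(\K),\qquad H=\PGL(\qp).$$
Let $T$ be the Bruhat--Tits tree of $G$, which has degree $p^2+1$ and boundary $\PP^1(\K)$.
A \emph{circle} is a $G$-translate of $C_0=\PP^1(\qp)$, and $\cC=G/H$ is the space of circles.
A \emph{Schottky group} is a finitely generated, torsion-free, non-abelian discrete subgroup $\Gamma<G$.
We write $\Lambda$ for its limit set and $S\subset T$ for the convex hull of $\Lambda$.
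The group $\Gamma$ acts freely on the vertices of $S$, and the convex core $\Gamma\bs S$ is a finite graph.

\begin{dfn}\label{def:hb}
A vertex of $S$ is \emph{branching} if its degree in $S$ is at least $p^2-p+3$.
The group $\Gamma$ is \emph{highly-branched} if all vertices of $S$ have degree at least $p^2-p+2$ and, for some $L\geq1$, any $L$ consecutive vertices of a geodesic of $S$ include a branching vertex.
\end{dfn}

This follows from condition (1) of \cite[Definition 1.1]{JL}; we do not need their condition (2) on rotation parts.
A torsion-free lattice is highly-branched, since then $S=T$.
Examples of infinite covolume are given in \cite[Section 2.5]{JL}.

We also recall the arithmetic lattices of $G$.
Let $E$ be a totally real number field with a place $w_0$ such that $E_{w_0}=\K$.
Let $\bG$ be an $E$-form of $\PGL$ that is compact at all real places, with an identification $\bG(E_{w_0})=G$.
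The elements of $\bG(E)$ lying in a given compact open subgroup of the finite adelic points away from $w_0$ form a cocompact lattice in $G$ \cite{Bor}.
A lattice is \emph{arithmetic} if it is commensurable with one of these.

\subsection{Main theorems}
Closed $H$-orbits in $\Gamma\bs G$ correspond to closed $\Gamma$-orbits in $\cC$.
Those that meet the convex core correspond to orbits in
$$\cC_\Lambda=\{C\in\cC: C\cap\Lambda\neq\varnothing\}.$$

\begin{thm}\label{thm:main}
For a highly-branched Schottky group $\Gamma<G$, the following are equivalent:
\begin{enumerate}
\item $\cC_\Lambda$ contains infinitely many closed $\Gamma$-orbits;
\item $\cC_\Lambda$ contains a closed $\Gamma$-orbit, and $\Gamma$ is contained in an arithmetic lattice.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:lattice}
If $\Gamma<G$ is a non-arithmetic lattice, then $\Gamma\bs G$ contains only finitely many closed $H$-orbits.
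\end{cor}
\begin{proof}
A lattice in $G$ is cocompact and has a torsion-free subgroup of finite index \cite{Ser,Lub}.
Apply Theorem \ref{thm:main} to that subgroup.
\end{proof}

There are only countably many arithmetic lattices up to conjugacy.
So the number of closed orbits is finite for all but countably many conjugacy classes of highly-branched groups.

The dynamical input for Theorem \ref{thm:main} is the following.
For a $\Gamma$-invariant Radon measure $\nu$ on $\cC_\Lambda$, put $\|\nu\|=\sum_{v\in\Gamma\bs S}\nu(\cC_v)$, where $\cC_v$ is the set of circles whose convex hull contains the vertex $v$.

\begin{thm}\label{thm:equi}
Let $\Gamma$ be highly-branched.
\begin{enumerate}
\item A $\Gamma$-invariant Radon measure on $\cC_\Lambda$ without atoms has a locally constant density with respect to the Haar measure of $G/H$.
\item Let $\nu_i$ be the counting measures on distinct closed orbits in $\cC_\Lambda$, normalized by $\|\nu_i\|=1$.
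Every limit point of $(\nu_i)$ is nonzero and has no atoms.
\end{enumerate}
\end{thm}

For lattices, Theorem \ref{thm:equi} belongs to the theory of \cite{R2,MT,MS}.
In infinite volume, we choose a ray at random by the non-backtracking walk on the intersection of $S$ with an $H$-subtree.
High-branchedness makes this walk spread out at every scale.
This is a measured form of thickness, and it lets us run Ratner's version of the unipotent blowup.

The same degree bound has a second use.
It gives the harmonic measure on $\Lambda$ dimension greater than $1$, so Marstrand's projection theorem relates it to the Haar measure on circles.
From this we obtain a superrigidity theorem for the Galois conjugates of $\Gamma$ (Theorem \ref{thm:super}), and arithmeticity follows.

\begin{rmk}
Several ideas are taken from earlier work.
Passing from equidistribution to superrigidity through a limit measure on a projective bundle is the strategy of \cite{BFMS}.
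Boundary maps that send circles to circles are central in \cite{MM} and \cite{KO}.
Martingale convergence replaces the ergodic theorem in the drift arguments of \cite{MM} and \cite{BQ1}.
Marstrand's theorem was brought into infinite volume unipotent dynamics in \cite{MO}, and Proposition \ref{prop:isol} is a tree version of the isolation estimates of \cite{MO2}.
The deduction of arithmeticity from superrigidity is that of Margulis.
\end{rmk}

\begin{rmk}
The proof gives no bound on the number of closed orbits.
We do not treat $p=2$, ramified extensions, or positive characteristic.
\end{rmk}

\section{Preliminaries}

This section fixes coordinates on the space of circles and records what high-branchedness says about a single circle.

\subsection{The Bruhat--Tits tree and nearby circles}
We normalize $|p|=1/p$ and write $z=\re z+\omega\im z$, entrywise for matrices.
Let $o\in T$ be the vertex fixed by $G_0=\PGL(\zp[\omega])$, and put
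$$u_z=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad a=\diag(p^{-1},1).$$
The vertices $a^io$, $i\ge0$, form the ray from $o$ to $\infty$.
For a vertex $v$ and $n\geq0$, let $G_n(v)$ be the pointwise stabilizer of the $n$-ball about $v$.
For $n\geq1$, the group $G_n=G_n(o)$ is the principal congruence subgroup of level $p^n$.

The convex hull $T_C$ of a circle $C$ is a subtree of degree $p+1$.
The set $\cC_v=\{C:v\in T_C\}$ is compact and open, and it is one orbit of $G_0(v)$.
For $C,C'\in\cC_v$, define the \emph{level}
$$\ell_v(C,C')=\sup\{n\geq0: C'\in G_n(v)C\}.$$
If $\ell_v\geq n$, then $T_C$ and $T_{C'}$ have the same $n$-ball about $v$.
The level changes by at most $1$ along an edge.

For $Y=\left(\begin{smallmatrix}y_1&y_2\\y_3&-y_1\end{smallmatrix}\right)\in\sll(\qp)$ and $t\in\qp$, we have
\begin{equation}\label{eq:conj}
u_{-t}Yu_t=\begin{pmatrix}y_1-y_3t&P_Y(t)\\y_3&-y_1+y_3t\end{pmatrix},\qquad P_Y(t)=y_2+2y_1t-y_3t^2 .
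\end{equation}
We regard $P_Y$ as a binary quadratic form, so that it may have roots at $\infty$.

\begin{lem}\label{lem:level}
\begin{enumerate}
\item If $\ell_o(C_0,C')\geq1$, then $C'=(1+\omega Y)C_0$ for some $Y\in p\,\sll(\zp)$, and $\ell_o(C_0,C')=\val Y$.
\item For $n\geq1$, the $G_{n+1}$-orbits in $G_nC_0$ are indexed by $p^n\sll(\zp)/p^{n+1}\sll(\zp)\cong\sll(\mathbb F_p)$.
For $Y\in p^n\sll(\zp)$, the element $1+\omega Y$ permutes them by translation by $Y$.
\item Suppose that $\ell_v(C,C')=n$ with $2\leq n<\infty$.
All but at most two neighbors of $v$ in $T_C$ have level $n-1$.
If one neighbor has level $n+1$, then all the others have level $n-1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $C'=qC_0$ with $q\equiv1$ mod $p$.
For $s\in p\zp$, write $(1+\omega s)q=R+\omega I=(1+\omega IR^{-1})R$, where $R$ and $I$ have entries in $\zp$.
The function $s\mapsto\tr(IR^{-1})$ takes values in $p\zp$ and has derivative $2$ mod $p$.
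By Hensel's lemma it has a zero, and we take $Y=IR^{-1}$ there.

Clearly the level is at least $\val Y$.
If it is at least $n$, then $c(1+\omega Y)$ is congruent mod $p^n$ to a matrix over $\zp$ for some unit $c$.
Thus $\im c+(\re c)Y\equiv0$.
Taking the trace gives $\im c\equiv0$, and hence $Y\equiv0$ mod $p^n$.

(2) We have $G_n/G_{n+1}\cong\sll(\mathbb F_{p^2})$, and the image of $H\cap G_n$ is $\sll(\mathbb F_p)$.

(3) We may take $v=o$, $C=C_0$ and $C'=(1+\omega Y)C_0$.
Conjugating \eqref{eq:conj} by $a$ shows that the neighbor $u_ta^{-1}o$, $t\in\zp$, has level
$$\min\{\val P_Y(t)-1,\ \val P_Y'(t),\ \val y_3+1\}.$$
The neighbor $ao$ is treated in the same way after a change of frame.
So a neighbor has level at least $n$ only if its direction is a root of the nonzero form $p^{-n}P_Y$ mod $p$.
It has level $n+1$ only if its direction is a double root.
\end{proof}

\subsection{Circles that meet the limit set}
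From now on $\Gamma$ is highly-branched.
After conjugating $\Gamma$, we may assume that $o\in S$.
Put $S_C=S\cap T_C$ and $\Gamma^C=\Stab_\Gamma(C)$.

The following count is the one used in \cite{JL}.
At a vertex of $S_C$, the degree of $S_C$ is at least
$$(p^2-p+2)+(p+1)-(p^2+1)=2,$$
and at a branching vertex it is at least $3$.
Hence $S_C\neq\varnothing$ if and only if $C\in\cC_\Lambda$.
In that case $S_C$ is the convex hull of $C\cap\Lambda$, and $C\cap\Lambda$ is infinite.
In particular, $\cC_\Lambda=\bigcup_{v\in S}\cC_v$ is both open and closed in $\cC$.

\begin{lem}\label{lem:closed}
If $C\in\cC_\Lambda$ and $\Gamma C$ is closed, then $\Gamma^C\bs S_C$ has a finite number $N_C$ of vertices, and $\Gamma^C$ is a non-abelian free group with limit set $C\cap\Lambda$.
For each $N$, only finitely many closed orbits have $N_C\leq N$.
\end{lem}

\begin{proof}
A countable closed orbit is discrete, so it meets each $\cC_v$ in a finite set.
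Therefore $N_C=\sum_{v\in\Gamma\bs S}|\Gamma C\cap\cC_v|$ is finite, and $\Gamma^C$ acts cocompactly on $S_C$.
The graph $\Gamma^C\bs S_C$ immerses in $\Gamma\bs S$, and there are finitely many immersions of graphs with at most $N$ vertices.
The immersion determines $\Gamma^C$ up to conjugacy in $\Gamma$, and the limit set of $\Gamma^C$ determines $C$.
\end{proof}

\section{Unipotent dynamics for invariant measures}

In this section we prove Theorem \ref{thm:equi}.
Let $\nu$ be a $\Gamma$-invariant Radon measure on $\cC_\Lambda$.
We use the groups
$$U_n=\{u_t:t\in p^{-n}\zp\},\qquad V_n=\{u_{\omega s}:s\in p^n\zp\},\qquad B=\diag(\zp^\times,1)\,U_0 .$$

\subsection{The non-backtracking measure and thickness}
Consider the compact set
$$X_+=\{\Gamma g\in\Gamma\bs G: go\in S,\ g\infty\in\Lambda\}.$$
An element $g$ as above determines the circle $C=gC_0$ and the ray $v_i=ga^io$, $i\geq0$, in $S_C$.
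This identifies $X_+/B$ with the set of $\Gamma$-orbits of pairs consisting of a circle $C$ and a ray in $S_C$.

Let $d_C(v)$ be the degree of $v$ in $S_C$.
Fix a path $v_0,\dots,v_n$ in $S$ with $n\geq1$, and a set $\mathcal D$ of circles whose hulls contain it.
To the set of pairs with $C\in\mathcal D$ whose ray begins with this path, we give the mass
\begin{equation}\label{eq:cyl}
\int_{\mathcal D}\ \prod_{i=1}^{n-1}\frac1{d_C(v_i)-1}\,d\nu(C).
\end{equation}
Thus the first edge is weighted by counting measure, and the ray continues as a non-backtracking random walk in $S_C$.
This defines a finite measure on $X_+/B$.
Let $m$ be its $B$-invariant lift to $X_+$.

For $x=\Gamma g\in X_+$, run the non-backtracking walk in $S_C$ for $n$ steps from $v_n$, as if it had arrived from $v_{n+1}$.
It ends at a vertex $gu_to$ with $t\in p^{-n}\zp/\zp$.
Let $\kappa_{x,n}$ be the $\zp$-invariant probability measure on $p^{-n}\zp$ that lifts the law of $t$.
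The walk has at least two choices once in every $L$ steps, so
\begin{equation}\label{eq:thick}
\kappa_{x,n}(t+p^{i-n}\zp)\leq2^{-\lfloor i/L\rfloor}\qquad(0\leq i\leq n).
\end{equation}
This is the form of thickness that we need.

The product in \eqref{eq:cyl} is unchanged when the path is reversed.
It follows that
$$A_nf(x)=\int f(xu_t)\,d\kappa_{x,n}(t)$$
is the conditional expectation of $f$, for the measure $m$, given the $\sigma$-algebra of Borel sets $\cE\subset X_+$ with $\cE U_n\cap X_+=\cE$.
These $\sigma$-algebras decrease with $n$.

Call $x$ \emph{generic} if $A_nf(x)$ converges for every continuous $f$, and write the limit as $\mu_x(f)$.
By the reverse martingale theorem, almost every point is generic, and $m=\int\mu_x\,dm(x)$.

\begin{lem}\label{lem:gen}
Let $x$ be generic.
\begin{enumerate}
\item If $t\in\qp$ and $xu_t\in X_+$, then $xu_t$ is generic and $\mu_{xu_t}=\mu_x$.
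\item If $q\in B$ or $q\in V_1$, then $xq$ is generic and $\mu_{xq}$ is the right translate $\mu_xq$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) and the case $q\in B$ follow from the definition of $A_n$.
An element $q\in V_1$ commutes with every $u_t$, and $a^{-i}qa^i\in G_1$ for $i\geq0$.
So $q$ fixes every vertex $u_ta^io$ with $i\geq 0$, together with its neighbors.
Hence $xq\in X_+$ and $\kappa_{xq,n}=\kappa_{x,n}$, which gives $A_nf(xq)=A_n(f(\,\cdot\,q))(x)$.
\end{proof}

\subsection{Unipotent blowup}
Put $n_0=4L+2$.

\begin{prop}\label{prop:blowup}
If $\nu$ has no atoms, then $m$ is invariant under $V_{n_0}$.
\end{prop}

\begin{proof}
Let $\cB$ be the set of generic $x$ for which $\mu_x$ is not $V_{n_0}$-invariant.
We assume that $m(\cB)>0$ and derive a contradiction.

By Lusin's theorem there is a compact set $\cE\subset\cB$, with $m(\cB-\cE)<m(\cB)/20$, on which $x\mapsto\mu_x$ is continuous.
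By Lemma \ref{lem:gen} we may replace $\cE$ by $\cE B$, and we have $A_n1_\cB=1$ on $\cB$.
Doob's maximal inequality, applied to $1_{\cB-\cE}$, shows that the $B$-invariant set
$$\cE'=\{x\in\cE: A_n1_\cE(x)\geq9/10\text{ for all }n\}$$
has positive measure.

\smallskip\noindent{\bf Step 1.} \emph{There are $x\in\cE'$ and $y=xq\in\cE'$ with}
\begin{equation}\label{eq:pair}
q=(1+\omega Y)\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad c\in\qp,\quad |c|\leq|y_3|,\quad (y_1,y_3)\neq(0,0),
\end{equation}
\emph{where $Y\in p\,\sll(\zp)$ is arbitrarily small.}

By martingale convergence, there are a finite path $\pi=(v_0,\dots,v_N)$ and a set $\mathcal D$ of circles, with $\nu(\mathcal D)>0$, having the following property.
For $C\in\mathcal D$ we have $\pi\subset S_C$, and the random continuation of $\pi$ in $S_C$ gives a point of $\cE'/B$ with probability greater than $3/4$.
Since $\nu$ has no atoms, $\mathcal D$ contains distinct circles $C,C'$ with $\ell_{v_0}(C,C')$ as large as we wish.

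Couple the two continuations.
They take the same step as long as the current vertex has level at least $1$, and they move independently afterwards.
With positive probability both give points of $\cE'/B$.
Fix such an outcome, with endpoints $\xi\in C$ and $\xi'\in C'$.

Let $g$ be a frame for $C$ and its ray, and write $C'=g(1+\omega Y)C_0$ by Lemma \ref{lem:level}.
A change of frame at $v_0$ conjugates $Y$ by an element of $H\cap G_0$.
The equality $y_1=y_3=0$ means that $\infty$ is a double root of $P_Y$.
This happens for at most one point $\xi\in C$.
The law of $\xi$ has no atoms, so we may assume that $(y_1,y_3)\ne(0,0)$.

For $0\leq i<\val y_3$, we have $a^{-i}(1+\omega Y)a^i\in G_1$, so the level at $ga^io$ is at least $1$.
Hence the two rays share the vertices $ga^io$ for $0\leq i\leq\val y_3$.
The element $1+\omega Y$ fixes the corresponding vertices $a^io$.
Therefore $\xi'=g(1+\omega Y)(1/c)$ with $c\in\qp$ and $|c|\leq|y_3|$.
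With $q$ as in \eqref{eq:pair}, the element $gq$ is a frame for $C'$ and its ray.
This proves Step 1.

\smallskip\noindent{\bf Step 2.} \emph{We follow the two points along their unipotent orbits.}

Let $n$ be the largest integer such that $|y_1|p^n\leq1/p$ and $|y_3|p^{2n}\leq1/p$.
It tends to infinity as $Y\to0$.
For $t\in p^{-n}\zp$, both $P_Y(t)$ and $ct^2$ lie in $p\zp$, and \eqref{eq:conj} gives
\begin{equation}\label{eq:drift}
u_{-t}\,q\,u_t\equiv u_{\omega P_Y(t)-ct^2}\pmod{p^{n+1}}.
\end{equation}
In particular, $q$ fixes $u_ta^io$ and its neighbors for $0\leq i\leq n$.
Thus $\kappa_{y,n}=\kappa_{x,n}$.

Since $n$ is maximal, the polynomial $s\mapsto P_Y(p^{-n}s)$ has a coefficient of absolute value at least $p^{-2}$.
Factoring it over $\overline{\qp}$ gives, for $s\in\zp$,
$$|P_Y(p^{-n}s)|\geq p^{-2}\prod_r|s-r|,$$
where $r$ runs over its roots with $|r|\leq1$.
So the set of $t\in p^{-n}\zp$ with $|P_Y(t)|<p^{-n_0}$ lies in two cosets of $p^{2L-n}\zp$.
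By \eqref{eq:thick}, it has $\kappa_{x,n}$-measure at most $1/2$ once $n\geq2L$.
Since $x,y\in\cE'$, there is $t\in p^{-n}\zp$ such that
$$xu_t\in\cE,\qquad yu_t\in\cE,\qquad p^{-n_0}\leq|P_Y(t)|\leq p^{-1}.$$

\smallskip\noindent{\bf Step 3.} \emph{We pass to the limit.}

Let $Y\to0$ and take a subsequence.
Then $x$ and $y$ converge to the same point $x_*\in\cE$, and $xu_t$ converges to some $z\in\cE$.
By \eqref{eq:drift}, $yu_t$ converges to $zu_{\omega s}u_{s'}\in\cE$, where $p^{-n_0}\leq|s|\leq p^{-1}$ and $s'\in\zp$.
Continuity on $\cE$ and Lemma \ref{lem:gen} give
$$\mu_z=\mu_{x_*}=\mu_{zu_{\omega s}u_{s'}}=\mu_z\,u_{\omega s}.$$
The closed group generated by $u_{\omega s}$ contains $V_{n_0}$.
This contradicts $z\in\cB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}(1)]
Let $v$ be a branching vertex, let $n\geq n_0$, and let $\mathcal K$ be a $G_n(v)$-orbit in $\cC_v$.
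By Lemma \ref{lem:level}(2), the $G_{n+1}(v)$-orbits $\mathcal K'\subset\mathcal K$ form an affine space over $\sll(\mathbb F_p)$.
All circles $C\in\mathcal K$ have the same edges at $v$ in $S_C$, and there are at least three of them.

Fix such an edge $e$.
By \eqref{eq:cyl}, the points of $X_+$ whose ray starts with $e$ and whose circle lies in $\mathcal K'$ have measure $\nu(\mathcal K')$.
The group $V_n$ does not change the first edge.
As $q$ runs uniformly over $V_n$, the class of the circle of $xq$ runs uniformly over a line in the affine space.
The direction of this line is the nilpotent line $N_e\subset\sll(\mathbb F_p)$ that fixes $e$.
By Proposition \ref{prop:blowup}, the function $\mathcal K'\mapsto\nu(\mathcal K')$ is therefore constant along $N_e$.

The nilpotent lines form a smooth conic in $\PP(\sll(\mathbb F_p))$, so any three of them span $\sll(\mathbb F_p)$.
Hence all $\mathcal K'\subset\mathcal K$ have the same mass.
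By induction on $n$, the restriction of $\nu$ to each $G_{n_0}(v)$-orbit in $\cC_v$ is a multiple of Haar measure.
Every $C\in\cC_\Lambda$ lies in such an orbit for some branching vertex $v$.
\end{proof}

\subsection{Limits of closed orbits}

\begin{prop}\label{prop:isol}
There is a constant $c$, depending only on $p$ and $L$, such that for every $n$,
$$\sum_{v\in\Gamma\bs S}(\nu\times\nu)\{(C,C')\in\cC_v^2: n\leq\ell_v(C,C')<\infty\}\leq c\,2^{-n/L}\|\nu\|^2 .$$
\end{prop}

\begin{proof}
Say that a directed edge of $S_C$ \emph{descends from $j$} for the pair $(C,C')$ if its initial vertex has level $j$ and its terminal vertex has level $j-1$.
Let $D_j$ be the sum, over the directed edges $e$ of $\Gamma\bs S$, of the $\nu\times\nu$-measure of the set of pairs for which $e$ descends from $j$.
Then $D_j\leq(p^2+1)\|\nu\|^2$.

Let $j\geq L+2$.
An edge descending from $j$ has at least two non-backtracking continuations by $L$ edges in $S_C$.
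By Lemma \ref{lem:level}(3), each of them ends with an edge descending from $j-L$, and this last edge determines the original one.
Since $\nu\times\nu$ is $\Gamma$-invariant, $D_{j-L}\geq2D_j$.
Thus $D_j\leq c'2^{-j/L}\|\nu\|^2$.

Now let $v\in S_C$ have finite level at least $n\geq L+2$.
Within distance $L$ of $v$, the tree $S_C$ has a vertex of degree at least $3$, and its level is at least $n-L$.
By Lemma \ref{lem:level}(3), some edge of $S_C$ at that vertex descends.
So the sum in the statement is at most a constant times $\sum_{j\geq n-L}D_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}(2)]
Let $\nu_i$ be carried by $\Gamma C_i$, and suppose that $\nu_i\to\nu$.
The sets $\cC_v$ are compact and open, so $\|\nu\|=1$.
Proposition \ref{prop:isol} gives
$$\sum_{v\in\Gamma\bs S}(\nu_i\times\nu_i)\{\ell_v\geq n\}\leq c\,2^{-n/L}+\frac1{N_{C_i}},$$
where the last term is the mass of the diagonal.
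It tends to $0$ by Lemma \ref{lem:closed}.
The sets $\{\ell_v\geq n\}$ are compact and open, so we may let $i\to\infty$ and then $n\to\infty$.
It follows that $\nu\times\nu$ gives no mass to the diagonal.
\end{proof}

\section{Closed orbits and superrigidity}

For an element $\gamma$ of $\PGL$ over any field, let $\tr^2\gamma$ be the square of its trace divided by its determinant.
The aim of this section is the following theorem, from which Theorem \ref{thm:main} will follow.

\begin{thm}\label{thm:super}
Let $k$ be a local field of characteristic zero.
Let $(\rho_1,\rho_2):\Gamma\to\PGL(k)\times\PGL(k)$ be a homomorphism with Zariski dense image, such that $\rho_1(\Gamma)$ is unbounded.
Suppose that there are infinitely many closed orbits $\Gamma C_i\subset\cC_\Lambda$, and elements $s_i\in\PGL(k)$, with
$$\rho_2(\gamma)=s_i\rho_1(\gamma)s_i^{-1}\qquad\text{for all }\gamma\in\Gamma^{C_i}.$$
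Then $k$ is a finite extension of $\qp$.
Moreover, there is a continuous embedding $\iota:\K\to\overline k$ such that $\tr^2\rho_1(\gamma)=\iota(\tr^2\gamma)$ for all $\gamma\in\Gamma$.
\end{thm}

\subsection{Harmonic measure and circles}
Observe the simple random walk on $S$ at its successive visits to $\Gamma o$.
This gives a random walk on $\Gamma$.
Its step law $\tau$ is symmetric, has an exponential moment, and has generating support.
Let $\vartheta$ be its hitting measure on $\Lambda$.
It is $\tau$-stationary and $\Gamma$-quasi-invariant, and it has full support.

For a vertex $w$, the function $(p^2-p+1)^{-d(\cdot,w)}$ is superharmonic on $S-\{w\}$, by the degree bound.
So the walk hits a vertex at distance $n$ with probability at most $(p^2-p+1)^{-n}$.
Consequently a ball of radius $r$ satisfies
\begin{equation}\label{eq:frost}
\vartheta(\text{ball of radius }r)\leq c\,r^{\delta},\qquad\delta=\log_p(p^2-p+1)>1 .
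\end{equation}
In particular, circles are $\vartheta$-null.

Let $M=\K^\times/\qp^\times\cong\mathbb Z/(p+1)\times\zp$, and write $[z]\in M$ for the class of $z$.
A circle $C$ has a tangent direction $\theta_\xi(C)\in M$ at each finite point $\xi\in C$.
Given distinct finite points $\xi,\eta$, the map $C\mapsto\theta_\xi(C)$ is a bijection from the circles through $\xi$ and $\eta$ onto $M$.
The identity $g'(x)g'(y)=(gx-gy)^2/(x-y)^2$ for M\"obius maps shows that
\begin{equation}\label{eq:dir}
\theta_\xi(C)\,\theta_\eta(C)=[(\xi-\eta)^2].
\end{equation}
Let $\zeta$ be the law of $(\xi,\eta,C)$ when $\xi$ and $\eta$ are independent with law $\vartheta$ and the direction of $C$ is uniform in $M$.
It is symmetric in $\xi$ and $\eta$.
We write $C(\xi,\eta,z)$ for the circle through three points.

Parts (1) and (2) of the next lemma come from $p$-adic versions of the theorems of Marstrand \cite{Mar} and Orponen \cite{Orp} on linear and radial projections.

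\begin{lem}\label{lem:proj}
\begin{enumerate}
\item The law of $C$ under $\zeta$ is absolutely continuous with respect to the Haar measure on $\cC$.
\item For every finite $\xi$ and $\vartheta$-almost every $\eta$, the law of $\theta_\xi(C(\xi,\eta,z))$, where $z$ has law $\vartheta$, is absolutely continuous on $M$.
Hence the image of $\vartheta^3$ under $(\xi,\eta,z)\mapsto(\xi,\eta,C(\xi,\eta,z))$ is absolutely continuous with respect to $\zeta$.
\item The zero set of a nonzero convergent power series in $\re z$ and $\im z$ on a ball of $\K$ is $\vartheta$-null.
\end{enumerate}
\end{lem}

\begin{proof}
Move $\xi$ to $\infty$, so that the circles through $\xi$ become lines.
Let $\vartheta'$ be the restriction of the transported measure to a ball in $\K$ of radius $R$.
By \eqref{eq:frost}, $\iint|z-z'|^{-1}d\vartheta'd\vartheta'<\infty$.

For a unit $\theta$, put $\pi_\theta(z)=\im(z/\theta)$.
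For $r\in p^{\mathbb Z}$, put $f_{\theta,r}(s)=r^{-1}\vartheta'\{z:|\pi_\theta z-s|\leq r\}$.
The set of $\theta$ with $|\pi_\theta z|\leq r$ has Haar measure at most $cr/|z|$.
Therefore
$$\int\|f_{\theta,r}\|_{L^2(\qp)}^2\,d\theta\leq c\iint|z-z'|^{-1}d\vartheta'd\vartheta'\qquad\text{for all }r.$$
The functions $f_{\theta,r}$ form a martingale as $r\to0$.
So for almost every $\theta$, the projection $\pi_\theta\vartheta'$ has a density $f_\theta\in L^2$.
By Doob's inequality, $f_\theta^*=\sup_rf_{\theta,r}$ satisfies $\int\|f^*_\theta\|_2^2\,d\theta<\infty$.

(1) Let $\Pi(\alpha,\alpha')$ be the law of a circle with uniform direction through two independent points with laws $\alpha$ and $\alpha'$.
Let $\lambda$ be the $G_0$-invariant probability measure on $\PP^1(\K)$.
We have just shown that $\Pi(\delta_\xi,\vartheta)\ll\Pi(\delta_\xi,\lambda)$ for every $\xi$.
Hence
$$\Pi(\vartheta,\vartheta)\ll\Pi(\vartheta,\lambda)=\Pi(\lambda,\vartheta)\ll\Pi(\lambda,\lambda).$$
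The last measure is $G$-quasi-invariant, so it is equivalent to Haar measure.

(2) Fix $\eta$ in the ball, and consider the image of $\vartheta'$ under $z\mapsto[z-\eta]$.
It gives the ball of radius $r$ about $[\theta]$ a mass of at most $Rr\,f^*_\theta(\pi_\theta\eta)$.
Moreover,
$$\iint f_\theta^*(\pi_\theta\eta)\,d\vartheta'(\eta)\,d\theta=\iint f_\theta^*f_\theta\,ds\,d\theta<\infty .$$
So for almost every $\eta$, the densities of this image at all scales are dominated by one integrable function of $\theta$.
This gives absolute continuity.
Now let the ball exhaust $\K$.

(3) At each zero, some partial derivative of the series vanishes and has nonzero gradient.
Thus the zero set lies in countably many analytic curves, and these are null by \eqref{eq:frost}.
\end{proof}

\subsection{Boundary maps}
We now assume the hypotheses of Theorem \ref{thm:super}.
For $b\in\Gamma^{\mathbb Z}$ with law $\tau^{\mathbb Z}$, put
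$$\xi(b)=\lim_n b_1\cdots b_no,\qquad\eta(b)=\lim_n b_0^{-1}b_{-1}^{-1}\cdots b_{-n}^{-1}o .$$
These points are independent with law $\vartheta$.
Let $\Omega$ be the space of pairs $(b,C)$, where $C$ is a circle through $\xi(b)$ and $\eta(b)$ with uniform direction.
The map $\Theta(b,C)=(\text{shift of }b,\ b_1^{-1}C)$ preserves this probability measure, and $(\xi(b),\eta(b),C)$ has law $\zeta$.

We use the following standard facts.
The space $(\Lambda,\vartheta)$ is the Poisson boundary of $(\Gamma,\tau)$ \cite{Kai}.
Oseledets' theorem holds over every local field \cite{Rag}.
Together with Furstenberg's theory \cite[Chapter 4]{BQ2}, they give:
\begin{itemize}
\item If $\rho_j(\Gamma)$ is unbounded, there is a measurable $\rho_j$-equivariant map $\varphi_j:\Lambda\to\PP^1(k)$.
The cocycle $\rho_j(b_1)^{-1}$ has two distinct Lyapunov exponents.
The Oseledets line of the smaller one is $\varphi_j(\xi(b))$, and that of the larger one is $\varphi_j(\eta(b))$.
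\item A stationary measure on the projective space of a strongly irreducible representation gives no mass to a proper projective subspace.
So $\varphi_j\vartheta$ has no atoms.
If both representations are unbounded, then applying this to their tensor product gives
\begin{equation}\label{eq:graph}
\vartheta\{z:\varphi_2(z)=s\varphi_1(z)\}=0\qquad\text{for every }s\in\PGL(k).
\end{equation}
\end{itemize}

Let $\Gamma$ act on the compact space $\PP=\PP(\mathrm M_2(k))$ by $\gamma\cdot s=\rho_2(\gamma)s\rho_1(\gamma)^{-1}$.
The group $\Gamma^{C_i}$ fixes $s_i$.
So the normalized counting measure $\nu_i$ on $\Gamma C_i$ lifts to an invariant measure on the orbit of $(C_i,s_i)$ in $\cC_\Lambda\times\PP$.
Pass to a convergent subsequence.

By Theorem \ref{thm:equi}, the limit projects to a measure equivalent to Haar measure on a nonempty, open, $\Gamma$-invariant set $\cC^+\subset\cC_\Lambda$.
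Disintegrating the limit gives a measurable map $\beta$ from $\cC^+$ to the probability measures on $\PP$.
It is $\Gamma$-equivariant Haar-almost everywhere.

Every circle in $\cC^+$ contains three points of $\Lambda$.
So the triples with $C(\xi,\eta,z)\in\cC^+$ have positive $\vartheta^3$-measure.

\begin{lem}\label{lem:dirac}
The group $\rho_2(\Gamma)$ is unbounded.
For $\vartheta^3$-almost every triple with $C=C(\xi,\eta,z)\in\cC^+$, the measure $\beta(C)$ is the Dirac mass at the element $s\in\PGL(k)$ that sends $\varphi_1(\xi),\varphi_1(\eta),\varphi_1(z)$ to $\varphi_2(\xi),\varphi_2(\eta),\varphi_2(z)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:proj}(1), the map $\beta$ defines a finite measure on $\{(b,C)\in\Omega:C\in\cC^+\}\times\PP$.
It is invariant under $(b,C,s)\mapsto(\Theta(b,C),b_1^{-1}\cdot s)$.
If $s$ has nonzero components in two Oseledets spaces of $\mathrm M_2(k)$, the ratio of their norms tends to $0$ or $\infty$ along the orbit.
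By Poincar\'e recurrence, almost every $s$ therefore lies in a single Oseledets space.

If $\rho_2$ is bounded, these spaces consist of the matrices that kill $\varphi_1(\xi)$ and of those that kill $\varphi_1(\eta)$.
If $\rho_2$ is unbounded, use bases adapted to $\varphi_j(\xi),\varphi_j(\eta)$ for $j=1,2$.
The two off-diagonal entries then carry the largest and the smallest exponent, and these are simple.
The remaining Oseledets spaces consist of diagonal matrices.

So for $\zeta$-almost every $(\xi,\eta,C)$ with $C\in\cC^+$, and $\beta(C)$-almost every $s$, one of the following holds:
\begin{itemize}
\item $s$ is singular, with kernel $\varphi_1(\xi)$ or $\varphi_1(\eta)$;
\item $\rho_2$ is unbounded, $s$ is invertible, $s\varphi_1(\xi)=\varphi_2(\xi)$ and $s\varphi_1(\eta)=\varphi_2(\eta)$.
\end{itemize}
By Lemma \ref{lem:proj}(2), this applies to each of the three pairs in almost every triple.
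The points $\varphi_1(\xi),\varphi_1(\eta),\varphi_1(z)$ are distinct, so no kernel belongs to all three pairs.
Hence $s$ is invertible and is as claimed.
\end{proof}

\subsection{Superrigidity}
Almost surely the points $\xi$ and $\varphi_j(\xi)$ are finite, so we may use affine coordinates.
Suppose that $C\in\cC^+$ and that $\beta(C)$ is the Dirac mass at an invertible $s$ with $s\varphi_1(\xi)=\varphi_2(\xi)$ and $s\varphi_1(\eta)=\varphi_2(\eta)$.
In this case put
$$\sL(\xi,\eta,C)=s'(\varphi_1(\xi))\in k^\times .$$
In all other cases put $\sL(\xi,\eta,C)=0$.

\begin{lem}\label{lem:hopf}
There is a measurable function $\sL(\xi,\theta)$ with $\sL(\xi,\eta,C)=\sL(\xi,\theta_\xi(C))$ for $\zeta$-almost every $(\xi,\eta,C)$.
\end{lem}

\begin{proof}
This is Hopf's argument.
Use the coordinates $(b,\theta)$ on $\Omega$, where $\theta=\theta_{\xi(b)}(C)$.
The map $\Theta$ multiplies $\theta$ by a factor that depends only on $(b_n)_{n\geq1}$.
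By equivariance of $\beta$, it also multiplies $\sL$ by a nonzero factor that depends only on $(b_n)_{n\geq1}$.
So two points with the same $(b_n)_{n\geq1}$ and the same $\theta$ have asymptotic orbits, along which $\sL$ is multiplied by the same factors.

Given $\varepsilon>0$, choose a compact set of measure at least $1-\varepsilon$ on which $\sL$ is continuous, and on which its nonzero values are bounded away from $0$.
By Birkhoff's theorem, the points outside a set of measure $2\varepsilon$ visit it with frequency greater than $1/2$.
Two such points as above visit it simultaneously infinitely often.
Hence $\sL$ has the same value at both.
Letting $\varepsilon\to0$, we see that $\sL$ does not depend on $(b_n)_{n\leq0}$, and hence not on $\eta$.
\end{proof}

\begin{lem}\label{lem:char}
For $\vartheta$-almost every $\xi$, the function $\sL(\xi,\cdot)$ agrees almost everywhere on $M$ with a function that is locally analytic if $k$ is a finite extension of $\qp$, and locally constant otherwise.
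The zero set of the latter function is open and closed.
\end{lem}

\begin{proof}
Put $D(\xi,\eta)=(\varphi_2(\xi)-\varphi_2(\eta))/(\varphi_1(\xi)-\varphi_1(\eta))$.
Apply Lemma \ref{lem:hopf} at both ends of the pair, and use \eqref{eq:dir}.
For almost every $(\xi,\eta,\theta)$, the numbers $\sL(\xi,\theta)$ and $\sL(\eta,[(\xi-\eta)^2]\theta^{-1})$ either both vanish or have product $D(\xi,\eta)^2$.

Follow this relation around a quadrilateral $\xi,\eta,\xi',\eta'$.
For $\vartheta^4$-almost every quadrilateral, we get
\begin{equation}\label{eq:quad}
\sL(\xi,u\theta)=w\,\sL(\xi,\theta)\qquad\text{for almost every }\theta,
\end{equation}
where
$$u=\left[\frac{(\xi-\eta')(\xi'-\eta)}{(\xi'-\eta')(\xi-\eta)}\right]^2,\qquad w=\left(\frac{D(\xi,\eta')D(\xi',\eta)}{D(\xi',\eta')D(\xi,\eta)}\right)^2 .$$

Fix a typical $\xi$ for which $\sL(\xi,\cdot)$ is not almost everywhere zero.
The pairs $(u,w)\in M\times k^\times$ that satisfy \eqref{eq:quad} form a closed subgroup, because translation on $M$ is continuous in measure.
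In this subgroup $u$ determines $w$.
Also $|w|=1$, since multiplication by $w$ preserves the distribution of $\sL(\xi,\cdot)$.
So the subgroup is compact, and it is the graph of a continuous character $\chi$ of a closed subgroup $M_\xi\subset M$.

For fixed $\xi,\eta,\xi'$, the points $\eta'$ that give a prescribed $u$ lie on finitely many circles, which are null.
Thus $M_\xi$ is infinite, and hence open in $M\cong\mathbb Z/(p+1)\times\zp$.
By Fubini's theorem, $\sL(\xi,\cdot)$ is almost everywhere a constant multiple of a translate of $\chi$ on each coset of $M_\xi$.

A continuous homomorphism $\zp\to k^\times$ is locally analytic if $k$ is a finite extension of $\qp$.
It has finite image if $k$ is Archimedean or has another residue characteristic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:super}]
Choose a circle in $\cC^+$ and four of its points in $\Lambda$.
Take a $\vartheta^3$-typical triple $\xi,\eta_1,\eta_2$ close to the first three points, and a small ball $W$ about the fourth.
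Since $\cC^+$ is open, we can arrange that $C(\xi,\eta_1,z)$ and $C(\xi,\eta_2,z)$ lie in $\cC^+$ for all $z\in W$.
Below we shrink $W$ several times, always to a ball of positive $\vartheta$-measure.

Change coordinates on $\PP^1(\K)$ and on both copies of $\PP^1(k)$, so that $\xi,\eta_1,\eta_2$ and their images under $\varphi_1,\varphi_2$ become $\infty,0,1$.
This conjugates $\Gamma$, $\rho_1$ and $\rho_2$, which does not affect the statement.

The two circles are now lines, with directions $[z]$ and $[z-1]$.
The corresponding elements $s$ of Lemma \ref{lem:dirac} are affine maps.
By Lemma \ref{lem:hopf}, their slopes are $R([z])$ and $R([z-1])$, where $R(\theta)=c_1/\sL(\xi,c_2\theta^{-1})$ and the constants $c_1,c_2$ come from the change of coordinates.
By Lemma \ref{lem:proj}(2), we may use here the version of $\sL(\xi,\cdot)$ given by Lemma \ref{lem:char}.
After shrinking $W$, we obtain, for $\vartheta$-almost every $z\in W$,
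\begin{equation}\label{eq:lin}
\varphi_2(z)=R([z])\,\varphi_1(z),\qquad\varphi_2(z)-1=R([z-1])\,(\varphi_1(z)-1).
\end{equation}

Suppose that $k$ is not a finite extension of $\qp$.
Then $R$ is locally constant, and the first equation contradicts \eqref{eq:graph}.
So $k$ is a finite extension of $\qp$, and $R$ is locally analytic.

At a point where $R([z])=R([z-1])$, the equations \eqref{eq:lin} give $\varphi_2(z)=\varphi_1(z)$.
By \eqref{eq:graph}, such points are null.
After shrinking $W$ again, $\varphi_1$ agrees almost everywhere on $W$ with
$$f(z)=\frac{1-R([z-1])}{R([z])-R([z-1])},$$
and $f$ is given on $W$ by a convergent power series in $\re z$ and $\im z$.

Enlarge $k$ so that it contains $\K$, and write $f$ as a series in $z$ and $\bar z$.
It is not constant, because $\varphi_1\vartheta$ has no atoms.
By Lemma \ref{lem:proj}(3), we may shrink $W$ so that $\partial f/\partial z$ or $\partial f/\partial\bar z$ vanishes nowhere on $W$.
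Let $\iota$ be the inclusion of $\K$ in the first case, and $z\mapsto\bar z$ in the second.

Let $\Gamma_W$ be the semigroup of nontrivial $\gamma\in\Gamma$ with $\gamma W\subset W$.
The attracting fixed point $\gamma^+$ of such an element lies in $W\cap\Lambda$.
The identity $f\circ\gamma=\rho_1(\gamma)\circ f$ holds almost everywhere on $W$.
By Lemma \ref{lem:proj}(3), after clearing denominators, it holds identically near $\gamma^+$.
So $\rho_1(\gamma)$ fixes $f(\gamma^+)$, and the chain rule gives
$$\rho_1(\gamma)'(f(\gamma^+))=\iota(\gamma'(\gamma^+)).$$
An element with multiplier $c$ at a fixed point has $\tr^2=c+c^{-1}+2$.
Therefore $\tr^2\rho_1(\gamma)=\iota(\tr^2\gamma)$ on $\Gamma_W$.

The semigroup $\Gamma_W$ generates $\Gamma$.
Indeed, given $\gamma\in\Gamma$, choose $\gamma_0\in\Gamma$ with $\gamma_0^+\in W$ and with repelling point outside $W\cup\{\gamma\gamma_0^+\}$.
Then $\gamma_0^n$ and $\gamma_0^n\gamma\gamma_0^n$ lie in $\Gamma_W$ for large $n$.

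The Zariski closure of the semigroup $\{(\iota(\gamma),\rho_1(\gamma)):\gamma\in\Gamma_W\}$ is a group.
So it contains $(\iota(\gamma),\rho_1(\gamma))$ for every $\gamma\in\Gamma$, and the trace identity holds on all of $\Gamma$.
\end{proof}

\subsection{Proof of the main theorem}
We use Vinberg's theorem \cite{Vin} in the following form.
Let $\Gamma'$ be a Zariski dense subgroup of $\PGL(F)$, where $F$ has characteristic zero, and let $E'\subset F$ be the field generated by $\tr^2\Gamma'$.
Then $\PGL$ has a unique $E'$-structure, with the given $F$-points, for which $\Gamma'$ consists of $E'$-points.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{(1) implies (2).}
Write $\bar\gamma$ for the Galois conjugate of $\gamma$ over $\qp$.

\smallskip\noindent{\bf Step 1.} \emph{The pairs $(\gamma,\bar\gamma)$, $\gamma\in\Gamma$, are Zariski dense in $\PGL\times\PGL$.}

Both projections are Zariski dense, since $\Gamma$ is not virtually solvable.
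If the claim fails, Goursat's lemma gives an element $s$ with $\bar\gamma=s\gamma s^{-1}$ for all $\gamma$.
Comparing attracting fixed points gives $\bar z=sz$ for all $z\in\Lambda$.
Moving three points of $\Lambda$ to $0,1,\infty$, we see that $\Lambda$ lies on a circle.
This contradicts \eqref{eq:frost}.

Let $E\subset\K$ be the field generated by $\tr^2\Gamma$.
Step 1 shows that $E\not\subset\qp$.
Hence $E$ is dense in $\K$.

\smallskip\noindent{\bf Step 2.} \emph{Theorem \ref{thm:super} applies to the Galois conjugates of $\Gamma$.}

Choose matrices representing a finite generating set of $\Gamma$.
Let $F\subset\K$ be the field generated by their entries and the conjugates of these entries.
It is finitely generated and contains $E$.

Let $C_i=g_iC_0$ represent the closed orbits.
For $\gamma\in\Gamma^{C_i}$ we have $g_i^{-1}\gamma g_i\in H$.
So $\bar\gamma=s_i\gamma s_i^{-1}$, where $s_i=\bar g_ig_i^{-1}$.
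By Lemma \ref{lem:closed}, the group $\Gamma^{C_i}$ has trivial centralizer.
Thus $s_i$ is the unique solution over $\overline\K$ of equations defined over $F$, and so $s_i\in\PGL(F)$.

Let $\sigma$ be an embedding of $F$ in a local field $k$, and put $\rho_1(\gamma)=\sigma(\gamma)$ and $\rho_2(\gamma)=\sigma(\bar\gamma)$.
By Step 1, Theorem \ref{thm:super} applies whenever $\rho_1$ is unbounded.
We conclude:
\begin{equation}\label{eq:bdd}
\text{$\sigma(\Gamma)$ is bounded, unless $\sigma$ induces on $E$ the topology of $\K$.}
\end{equation}

\smallskip\noindent{\bf Step 3.} \emph{The group $\Gamma$ lies in an arithmetic lattice.}

If some $\tr^2\gamma$ were transcendental, an embedding $F\to\mathbb C$ would send it to a number of modulus greater than $4$.
This contradicts \eqref{eq:bdd}.
So $E$ is algebraic, and it is a number field because $F$ is finitely generated.
The inclusion $E\subset\K$ defines a place $w_0$ with $E_{w_0}=\K$.

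By Vinberg's theorem, $\Gamma\subset\bG(E)$ for an $E$-form $\bG$ of $\PGL$ with $\bG(E_{w_0})=G$.
Let $w\neq w_0$ be a place of $E$.
Since $E_w$ has infinite transcendence degree over $E$, the embedding $E\to E_w$ extends to an embedding of $F$ in a finite extension of $E_w$.
By \eqref{eq:bdd}, the group $\Gamma$ is bounded in $\bG(E_w)$.

If $w$ is Archimedean, then $\tr^2\Gamma$ is real at $w$, so $w$ is a real place.
The group $\bG(E_w)$ has a compact Zariski dense subgroup, so it is compact.
If $w$ is finite, then $\Gamma$ lies in a compact open subgroup of $\bG(E_w)$.
Since $\Gamma$ is finitely generated, this can be taken to be the standard one for almost all $w$.
These subgroups define an arithmetic lattice that contains $\Gamma$.

\smallskip\noindent\emph{(2) implies (1).}
Let $\Gamma$ lie in a lattice commensurable with $\Delta$, where $\Delta\subset\bG(E)$ is defined by adelic conditions as in the introduction.
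Let $\Gamma C\subset\cC_\Lambda$ be closed.
The group $\Gamma'=\Gamma^C\cap\Delta$ is unbounded and Zariski dense, and it lies in $\Stab_G(C)\cong H$.

Let $E'\subset E\cap\qp$ be the field generated by $\tr^2\Gamma'$, and let $w'$ be the restriction of $w_0$ to $E'$.
Vinberg's theorem gives an $E'$-form $\bH$ of $\bG$ with $\Gamma'\subset\bH(E')$ and $\bH(E'_{w'})=\Stab_G(C)$.

The group $\Gamma'$ is unbounded at $w'$ and bounded at every place of $E$ other than $w_0$.
So $w_0$ is the only place of $E$ above $w'$.
Hence $\Delta\cap\bH(E')$ is defined by compact open conditions at the finite places of $E'$ other than $w'$.
It is therefore a cocompact lattice in $\Stab_G(C)$, and $\Delta C$ is closed and discrete.

The group $\bG(E)$ commensurates $\Delta$.
So $\Gamma gC$ is closed and discrete for every $g\in\bG(E)$.
By weak approximation, $\bG(E)$ is dense in $G$.
Thus circles with closed $\Gamma$-orbit are dense in $\cC_o\subset\cC_\Lambda$.
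Each closed orbit meets $\cC_o$ in a finite set, so there are infinitely many closed orbits in $\cC_\Lambda$.
\end{proof}

\end{document}
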